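# Badly approximable vectors on self-affine sets, smooth manifolds and friendly measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Das, Fishman, Simmons and Urbański found badly approximable vectors in conformal fractals by approximating them from within by hyperplane diffuse subsets. We make this method affinely invariant, so that it applies to sets with no diffuse subset at all. We prove that badly approximable vectors have full Hausdorff dimension in every Barański sponge not contained in a hyperplane, including those with a dimension gap. In every self-affine set not contained in a hyperplane, they have at least the dynamical dimension. We also prove that they are hyperplane absolute winning on nondegenerate manifolds of finite smoothness, and we remove the word "absolutely" from the Kleinbock–Weiss theorem on absolutely friendly measures.

## 1. Introduction

A *weight* is a vector $r\in[0,1]^d$ with $\sum r_i=1$. Put
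$$\mathrm{Bad}(r)=\Big\{x\in\mathbb R^d:\ \inf_{q\ge1,\ p\in\mathbb Z^d}\ \max_i q^{r_i}|qx_i-p_i|>0\Big\}.$$
Equal weights give the set $\mathrm{Bad}$ of badly approximable vectors. It misses every rational hyperplane. We write $\dim$ for Hausdorff dimension and $\|f\|_K=\sup_K|f|$.

### Previous results

**Self-affine sets.** Das, Fishman, Simmons and Urbański [7] proved that $\mathrm{Bad}$ has full dimension in irreducible conformal limit sets. Their idea is to construct subsystems of almost full dimension that are *hyperplane diffuse*: in each ball, they leave every slab whose thickness is a fixed fraction of the radius.

Now let $X$ be the attractor of finitely many invertible affine contractions $\phi_a$, $a\in\Lambda$, with coding map $\pi$. Its *dynamical dimension* $\dim_DX$ is the supremum of $\dim\pi_*\mu$ over ergodic shift-invariant measures $\mu$. We call $X$ a *Barański sponge* if $\Lambda\subset\Lambda_1\times\dots\times\Lambda_d$ and $\phi_a(x)=(\phi_{i,a_i}(x_i))_i$, where for each $i$ the similarities $\phi_{i,b}$, $b\in\Lambda_i$, map $(0,1)$ to disjoint subintervals of $(0,1)$.

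In [8] the same authors proved $\dim(X\cap\mathrm{Bad})\ge\dim_DX$ for Barański sponges that satisfy a strong irreducibility condition and have distinguishable coordinates. One can have $\dim_DX<\dim X$ [9], and they left full dimension as an open problem. They also showed that diffuseness cannot handle all sponges. For example, the attractor of
$$(x,y)\mapsto(x/3,\ y/2),\qquad (x,y)\mapsto((x+2)/3,\ (y+1)/2)$$
lies in no line but has no hyperplane diffuse subset.

**Manifolds.** Full dimension of $\mathrm{Bad}(r)$ on nondegenerate manifolds is due to Badziahin–Velani [2], Beresnevich [3] and Yang [21]. The stronger winning property was asked for in [2, Conjecture D] and [5, Problem 3]. It is known for $C^2$ planar curves [1], for $\mathbb R^d$ [4], and for analytic curves [5]. Datta and Shao [10] recently proved it for analytic manifolds. The finitely smooth case is recorded as open in [22].

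**Friendly measures.** Kleinbock and Weiss [17] proved that
$$\dim(\mathrm{Bad}\cap\operatorname{supp}\mu)\ge\inf_{x\in\operatorname{supp}\mu}\underline d_\mu(x),\qquad \underline d_\mu(x)=\liminf_{\rho\to0}\frac{\log\mu(B(x,\rho))}{\log\rho},$$
when $\mu$ is *absolutely* friendly; see also [18]. For the larger class of friendly measures of Kleinbock, Lindenstrauss and Weiss [16], even nonemptiness was, to my knowledge, unknown.

### New results

In Theorems A and B, $S$ is any countable intersection of sets $\mathrm{Bad}(r)$.

**Theorem A.** *Let $X\subset\mathbb R^d$ be a self-affine set not contained in a hyperplane.*

1. *If $X$ is a Barański sponge, or if all the $\phi_a$ have the same linear part, then $\dim(X\cap S)=\dim X$.*
2. *In all cases, $\dim(X\cap S)\ge\dim_DX$.*

Part 1 settles the problem of [8]. Part 2 assumes no separation, irreducibility or domination, and gives full dimension whenever $\dim_DX=\dim X$.

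A map $F:U\to\mathbb R^d$, with $U\subset\mathbb R^m$ open, is *nondegenerate at $z$* if, for some $\ell$, it is $C^\ell$ near $z$ and its partial derivatives at $z$ of orders $1,\dots,\ell$ span $\mathbb R^d$.

**Theorem B.** *Let $U_0$ be the set of points at which $F$ is nondegenerate. Then $F^{-1}(S)\cup(\mathbb R^m\setminus U_0)$ is hyperplane absolute winning. In particular, if $U_0=U$, then $F^{-1}(S)$ is hyperplane absolute winning in $U$.*

**Theorem C.** *Let $\mu$ be a friendly measure on $\mathbb R^d$, let $r$ be a weight with positive entries, and let $O$ be an open set meeting $\operatorname{supp}\mu$. Then $\mathrm{Bad}(r)\cap O\cap\operatorname{supp}\mu$ is nonempty and has dimension at least $\inf_{x\in O\cap\operatorname{supp}\mu}\underline d_\mu(x)$.*

Two limitations should be noted. For a self-affine set with a dimension gap that is not covered by Theorem A(1), I obtain only the bound in A(2). Theorem C treats one weight at a time.

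### The affine game

We measure the thickness of a slab against the width of the set in the same direction, rather than against its diameter.

Bob chooses $\beta\in(0,1)$ and a compact set $K_0\subset\mathbb R^d$ not contained in a hyperplane. At move $n\ge0$, Alice names an affine function $f_n:\mathbb R^d\to\mathbb R$. Bob then chooses a nonempty compact set $K_{n+1}\subset K_n$ such that

- **(G1)** $\|f\|_{K_{n+1}}\ge\beta\|f\|_{K_n}$ for every affine function $f$;
- **(G2)** $|f_n|\ge\beta\|f_n\|_{K_n}$ everywhere on $K_{n+1}$.

The sets $K_n$ may become arbitrarily flat, in directions that Bob chooses as he plays. A set $S$ is *affinely winning* if, for all $\beta$ and $K_0$, Alice can ensure that $\bigcap K_n\subset S$ in every infinite play with $\operatorname{diam}K_n\to0$.

**Theorem D.** *Every $\mathrm{Bad}(r)$ is affinely winning. Countable intersections of affinely winning sets are affinely winning.*

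We prove Theorems A and B for every affinely winning $S$. The proof of Theorem D is elementary and self-contained.

**Sources of ideas.** Inner approximation by large subsystems is the idea of [7], and our subsystems are built in the manner of Katok's horseshoes [15]. Submodularity of covolumes, with thresholds convex in the rank, comes from Eskin–Margulis–Mozes [11]. The fact that small covolume along a long segment constrains the position of a subspace also underlies [4, 5] and Wu's theorem on matrices [20]. Lemma 8 is a local lemma in the style of Peres–Schlag [19].

## 2. At most one dangerous subgroup

Fix a weight with $r_*=\min r_i>0$, put $N=d+1$, and fix $K_0$ as above. In this section $K,K'$ are compact subsets of $K_0$ not contained in a hyperplane. Times $t$ are nonnegative integers, and vector norms are Euclidean.

Let $\mathrm{wd}_i(K)$ be the diameter of the $i$th coordinate projection of $K$, and put $R=\max_i\mathrm{wd}_i(K_0)$. The *clock* $s(K)$ is the largest integer $s$ such that
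$$e^{(1+r_i)s}\,\mathrm{wd}_i(K)\le R\quad\text{for all }i.$$
Thus $s(K)\ge s(K_0)=0$ and $\operatorname{diam}K\le\sqrt d\,Re^{-s(K)}$.

Put $\Delta=\lceil\log(1/\beta)\rceil$. Suppose $K'\subset K$ satisfy (G1). Applying (G1) to $x_i$ minus the midpoint of its range on $K'$ gives $\mathrm{wd}_i(K')\ge\beta\,\mathrm{wd}_i(K)$. Hence
$$s(K)\le s(K')\le s(K)+\Delta.\tag{1}$$

Define unimodular linear maps of $\mathbb R^N=\mathbb Re_0\oplus\mathbb R^d$ by
$$L_{t,x}(z_0,z)=\big(e^t(z_0+z\cdot x),\ e^{-r_1t}z_1,\dots,e^{-r_dt}z_d\big).$$
"Subgroup" will mean primitive subgroup of $\mathbb Z^N$. Let $\Gamma\vee\Gamma'$ be the smallest subgroup containing $\Gamma$ and $\Gamma'$. Let $v_\Gamma$ be the wedge of a basis of $\Gamma$, and put
$$h_K(t,\Gamma)=\log\max_{x\in K}|L_{t,x}v_\Gamma|.$$
This is $0$ in ranks $0$ and $N$.

Suppose $\Gamma$ has rank $k\in[1,d]$. Write $v_\Gamma=e_0\wedge a+b$ with $a\in\bigwedge^{k-1}\mathbb Z^d$ and $b\in\bigwedge^k\mathbb Z^d$. Let $D_t=\operatorname{diag}(e^{-r_it})$, and let $\iota$ denote contraction. Then
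$$L_{t,x}v_\Gamma=e_0\wedge a(t,x)+b(t),\qquad a(t,x)=e^tD_t(a+\iota_xb),\qquad b(t)=D_tb.$$
This gives three facts.

- Each coordinate of $a(t,x)$ is $e^{ct}$ times an affine function of $x$ with integer coefficients, for some $c\in[r_*,1]$. These functions are not all zero.
- Each coordinate of $b(t)$ is $e^{-ct}$ times an integer, for some $c\in[0,1]$.
- With $y_i=e^{(1+r_i)t}(x_i'-x_i)$,
$$a(t,x')-a(t,x)=\iota_yb(t).\tag{2}$$

A *witness* for $(K,t,\Gamma)$ is an affine function $f$ such that $|f(x)|\le|L_{t,x}v_\Gamma|$ for all $x$ and $\|f\|_K=e^{h_K(t,\Gamma)}$. One always exists: take the inner product of $L_{t,x}v_\Gamma$ with its unit direction at a maximizing point.

In Sections 2 and 3, $C\ge1$ is a fixed constant, depending only on $r$ and $K_0$, that is large enough for the next two lemmas.

**Lemma 1.** *Let $\Gamma$ have rank in $[1,d]$.*

*(a) $|h_K(t,\Gamma)-h_K(t',\Gamma)|\le|t-t'|$.*

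*(b) $h_{K_0}(t,\Gamma)\ge r_*t-C$.*

*(c) If $K'\subset K$, then $h_K(t,\Gamma)-h_{K'}(t,\Gamma)\ge0$. This difference is at most $\Delta$ if (G1) holds, and at most $C$ if $t\le s(K)$.*

*Proof.* Parts (a) and (b) follow from the description of the coordinates, since $\|\cdot\|_{K_0}$ is a norm on affine functions. For the bound $\Delta$, apply (G1) to a witness. If $t\le s(K)$ and $x,x'\in K$, then $|y|\le\sqrt dR$ in (2). Hence $|L_{t,x'}v_\Gamma|\le(1+\sqrt dR)|L_{t,x}v_\Gamma|$. ∎

**Lemma 2.** *Write $h=h_K(t,\cdot)$, and let $\Gamma,\Gamma'$ have ranks in $[1,d]$.*

*(a) $h(\Gamma\cap\Gamma')+h(\Gamma\vee\Gamma')\le h(\Gamma)+h(\Gamma')+C$.*

*(b) Suppose that $\Gamma\vee\Gamma'=\mathbb Z^N$ and $\sigma=t-s(K)\ge1$. Suppose also that $\log|b(t)|\ge h(\Gamma)-D$, and that the corresponding inequality holds for $\Gamma'$. Then*
$$h(\Gamma\cap\Gamma')\le h(\Gamma)+h(\Gamma')+C+D-\sigma.$$

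*Proof.* Fix $z\in\mathbb R^d$, put $L=L_{t,z}$, and let $W,W'$ be the spans of $L\Gamma,L\Gamma'$. Extend an orthonormal basis of $W\cap W'$ to orthonormal bases of $W$ and $W'$. Together these give a basis of $W+W'$ consisting of unit vectors. Let $\upsilon\le1$ be the volume that it spans.

Similarly, extend a basis of $\Gamma\cap\Gamma'$ to bases of $\Gamma$ and $\Gamma'$. Taking wedges shows that $L(\Gamma+\Gamma')$ has covolume $\upsilon|Lv_\Gamma||Lv_{\Gamma'}|/|Lv_{\Gamma\cap\Gamma'}|$. Since $\Gamma+\Gamma'$ has finite index in $\Gamma\vee\Gamma'$,
$$|Lv_{\Gamma\cap\Gamma'}|\,|Lv_{\Gamma\vee\Gamma'}|\le\upsilon\,|Lv_\Gamma|\,|Lv_{\Gamma'}|.\tag{3}$$

(a) Take witnesses $f,f'$ for $\Gamma\cap\Gamma'$ and $\Gamma\vee\Gamma'$. Join by a segment two points of $K$ at which $|f|$ and $|f'|$ are respectively maximal. The inequality $|f|<\|f\|_K/6$ holds on at most $2/5$ of the segment, and likewise for $f'$. So some $z$ on the segment satisfies neither inequality. By convexity, $|L_{t,z}v_\Gamma|\le e^{h(\Gamma)}$, and likewise for $\Gamma'$. Now apply (3).

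(b) By the definition of the clock, there are $x,x'\in K$ for which $|y|\ge Re^{\sigma-1}$ in (2). Put $\xi=y/|y|$. Since $|\iota_yb(t)|\le2e^{h(\Gamma)}$,
$$|\iota_\xi b(t)|/|b(t)|\le\eta:=2R^{-1}e^{D-\sigma+1}.$$
For every $z$, the nonzero decomposable vector $b(t)$ represents the projection of $W$ to $\mathbb R^d$. The left side above is the length of the orthogonal projection of $\xi$ onto that subspace. Hence $|\langle\xi,v\rangle|\le\eta|v|$ for $v\in W$, and likewise for $v\in W'$.

Here $\upsilon$ is the absolute determinant of $N$ unit vectors. Expanding along the $\xi$ coordinate gives $\upsilon\le N\eta$. Apply (3) at a point $z\in K$ that maximizes its left side. ∎

Let $A\ge16(C+\Delta)$ be a parameter. With $\sigma_+=\max(\sigma,0)$, put
$$\varepsilon=\frac{r_*}{10N^2},\qquad \theta_k(\sigma)=\varepsilon k^2\sigma_+-Ak(N-k),\qquad M(\sigma)=\frac{\varepsilon\sigma_++A}{4}.$$
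Both functions are nondecreasing, and $M\ge4(C+\Delta)$. Call $K$ *safe* if
$$h_K(t,\Gamma)\ge\theta_k(t-s(K))$$
for all $t\ge0$ and all $\Gamma$ of every rank $k\in[1,d]$.

**Proposition 3.** *Let $K$ be safe, $t\ge0$, $\sigma=t-s(K)$ and $1\le k\le d$. At most one subgroup $\Gamma$ of rank $k$ satisfies*
$$h_K(t,\Gamma)\le\theta_k(\sigma)+2M(\sigma).$$

*Proof.* We omit the argument $\sigma$ and write $h=h_K(t,\cdot)$. Suppose that $\Gamma\ne\Gamma'$ both satisfy the inequality. Then $\Gamma\cap\Gamma'$ and $\Gamma\vee\Gamma'$ have ranks $k-m$ and $k+m$ for some $m\ge1$. Since $\theta_{k-m}+\theta_{k+m}-2\theta_k=8m^2M$,
$$h(\Gamma)+h(\Gamma')+C\le\theta_{k-m}+\theta_{k+m}-3M.\tag{4}$$
We have $h(\Gamma\cap\Gamma')\ge\theta_{k-m}$, also in rank $0$. So Lemma 2(a) gives $h(\Gamma\vee\Gamma')\le\theta_{k+m}-3M$. Safety forces $k+m=N$. Then $3M\le\theta_N=r_*\sigma_+/10$, so
$$\sigma\ge30M/r_*.$$

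We now look at an earlier time. Put $u=\lceil5M/r_*\rceil$, so that $u\le6M/r_*\le\sigma\le t$. Safety gives
$$h_K(t-u,\Gamma)\ge\theta_k-r_*u/10\ge\theta_k-M.$$
On the other hand, for $x\in K$,
$$|a(t-u,x)|\le e^{-r_*u}|a(t,x)|\le e^{\theta_k-3M}.$$
Hence $|b(t-u)|\ge e^{\theta_k-M}-e^{\theta_k-3M}\ge e^{\theta_k-2M}$. It follows that
$$\log|b(t)|\ge\theta_k-2M-u\ge h(\Gamma)-10M/r_*\ge h(\Gamma)-\sigma/3.$$
The same holds for $\Gamma'$. Lemma 2(b) and (4) now give
$$\theta_{k-m}\le h(\Gamma\cap\Gamma')\le\theta_{k-m}+\theta_N-2\sigma/3.$$
This contradicts $\theta_N\le\sigma/10$. ∎

## 3. Proof of Theorem D

Let $K_0\supset K_1\supset\cdots$ satisfy (G1), and write $s_n=s(K_n)$ and $h_n=h_{K_n}$. For $\Gamma$ of rank $k\in[1,d]$, say that $(t,\Gamma)$ is *exposed at $n$* if
$$h_n(t,\Gamma)<\theta_k(t-s_n)+M(t-s_n).$$

**Lemma 4.** *Fix $n$. Suppose that whenever $(t,\Gamma)$ is first exposed at an index $l<n$, and $\sigma=t-s_l\ge1$, we have*
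$$h_n(t,\Gamma)\ge h_l(t,\Gamma)-\tfrac34M(\sigma).\tag{5}$$
*Then $K_n$ is safe.*

*Proof.* Only pairs exposed at $n$ need checking. Let such a pair be first exposed at $l\le n$, and put $\sigma=t-s_l$. Since $\theta_k(t)+M(t)\le r_*t-3A/4$, Lemma 1(b) shows that $l\ge1$. The pair is not exposed at $l-1$, so
$$h_l(t,\Gamma)\ge h_{l-1}(t,\Gamma)-\Delta\ge\theta_k(\sigma)+\tfrac34M(\sigma).$$
Inequality (5) also holds if $l=n$, trivially, and if $\sigma\le0$, by Lemma 1(c). In all cases, therefore, $h_n(t,\Gamma)\ge\theta_k(\sigma)\ge\theta_k(t-s_n)$. ∎

**Lemma 5.** *If all $K_n$ are safe and $\bigcap K_n=\{x\}$, then $x\in\mathrm{Bad}(r)$.*

*Proof.* We have $s_n\to\infty$. So $|L_{t,x}v_\Gamma|\ge c:=e^{-Ad}$ for all $t\ge0$ and all $\Gamma$ of rank $d$. Let $(q,p)$ be primitive with $q\ge1$, and take $\Gamma=(q,p)^\perp\cap\mathbb Z^N$. By duality,
$$c\le|L_{t,x}^{-\mathsf T}(q,p)|\le e^{-t}q+\sum_ie^{r_it}|qx_i-p_i|.$$
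Take the least $t$ with $e^{-t}q\le c/2$. Then $e^t\le2eq/c$, and so $\max_iq^{r_i}|qx_i-p_i|\ge c^2/(4ed)$. Passing to a multiple of $(q,p)$ only increases the left side. ∎

**Alice's schedule.** Assign disjoint residue classes of moves to the pairs $(k,j)$ with $1\le k\le d$ and $j\ge1$. The modulus for $(k,j)$ is the power of two in $[2dj^2,4dj^2)$. The reciprocals of these moduli sum to at most $\pi^2/12<1$. So the classes can be chosen greedily, in order of nondecreasing modulus.

For $\sigma\ge1$ put $E(\sigma)=(4d\Delta+3)\lceil\sigma^{1/3}\rceil^2$. Since $E(\sigma)=o(\sigma)$, we can take $A$ so large that $6E(\sigma)\le M(\sigma)$ for all $\sigma\ge1$.

**Alice's strategy.** At a move $m$ in the class of $(k,j)$, put $t'=s_m+j^3$. If some $\Gamma$ of rank $k$ satisfies
$$h_m(t',\Gamma)\le\theta_k(j^3)+2M(j^3),\tag{6}$$
Alice picks one and names a witness for $(K_m,t',\Gamma)$. In all other cases she names the constant function $1$.

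**Every $K_n$ is safe.** Assume that $K_m$ is safe for all $m<n$. We verify (5) for a pair $(t,\Gamma)$ of rank $k$, with $l$ and $\sigma$ as in Lemma 4.

Put $j=\lceil\sigma^{1/3}\rceil$ and $E=E(\sigma)$. Let $m\ge l$ be the first move in the class of $(k,j)$. Then $m-l<4dj^2$, so $\Delta(m-l)\le E$. If $n\le m$, Lemma 1(c) gives (5).

Suppose that $n>m$, and put $t'=s_m+j^3$. By (1) and $0\le j^3-\sigma\le3j^2$, we have $0\le t'-t\le E$. Therefore
$$h_m(t',\Gamma)\le h_l(t,\Gamma)+E\le\theta_k(\sigma)+2M(\sigma),$$
so (6) holds. Since $K_m$ is safe, Proposition 3 shows that Alice picked this very $\Gamma$. By (G2) and Lemma 1,
$$\begin{aligned}h_n(t,\Gamma)&\ge h_n(t',\Gamma)-E\ge h_m(t',\Gamma)-\Delta-E\\&\ge h_m(t,\Gamma)-\Delta-2E\ge h_l(t,\Gamma)-4E.\end{aligned}$$
This proves (5). By Lemmas 4 and 5, $\mathrm{Bad}(r)$ is affinely winning.

**Zero weights.** Let $P$ be the projection onto the coordinates of positive weight. If Alice names only functions $f\circ P$, the sets $PK_n$ form a legal play. Moreover, $P^{-1}\mathrm{Bad}(Pr)\subset\mathrm{Bad}(r)$. So this case reduces to the previous one.

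**Intersections.** Split the moves into disjoint progressions with differences $2^j$, $j\ge1$. Along the $j$th progression, Bob's sets form a legal play with parameter $\beta^{2^j}$. There Alice uses her strategy for the $j$th target set. ∎

## 4. Proof of Theorem A

Write $\phi_a(x)=T_ax+c_a$ and $\lambda=\max\|T_a\|<1$. For a word $w$, let $\phi_w$ and $T_w$ be the corresponding compositions. Let $S$ be affinely winning.

Since $\|\cdot\|_X$ is a norm on affine functions, $|\nabla f|=O(\|f\|_X)$. So there is $m_0$ such that for every affine $f$, some $u\in\Lambda^{m_0}$ satisfies
$$|f|\ge\tfrac12\|f\|_X\quad\text{on }\phi_uX.\tag{7}$$
Indeed, take a cylinder containing a point where $|f|$ is maximal.

**Lemma 6.** *For each $u\in\Lambda^{m_0}$ fix a word $u^*$ beginning with $u$. Let $\mathcal W$ be a finite set of words. To each $(w_j)\in\mathcal W^{\mathbb N}$ one can assign words $u_j\in\Lambda^{m_0}$, with $u_j$ depending only on $w_1,\dots,w_{j-1}$, so that*
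$$\pi(u_1^*w_1u_2^*w_2\cdots)\in S.$$

*Proof.* By equivalence of norms, there is $\beta\in(0,1/2]$ with $\|g\circ\phi_{u^*w}\|_X\ge\beta\|g\|_X$ for all affine $g$, all $u$ and all $w\in\mathcal W$. Let Bob play $K_0=X$ and $K_j=\phi_{u_1^*w_1\cdots u_j^*w_j}X$. Then (G1) holds. When the current set is $\phi_zX$ and Alice's winning strategy names $f$, Bob chooses the next $u$ by applying (7) to $f\circ\phi_z$. This gives (G2), whichever $w$ follows. ∎

### Part 1

Apply Lemma 6 with $u^*=u$ and $\mathcal W=\Lambda^n$. We obtain a map $\Theta$ of $\Lambda^{\mathbb N}$ that overwrites the first $m_0$ letters of each block of length $m_0+n$. The set $Y=\pi\Theta(\Lambda^{\mathbb N})$ lies in $X\cap S$.

Let $Q$ be a ball of radius $\rho<1$, and let $J$ be least with $\lambda^J\le\rho$. At most $J'=m_0(J/n+1)$ of the first $J$ positions are overwritten. We claim that
$$\{\pi\omega:\ \pi\Theta\omega\in Q\}$$
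can be covered by $C_1^{J'+1}$ balls of radius $\rho$, where $C_1$ is independent of $n$ and $Q$.

Suppose first that all $T_a$ equal $T$. Then $\pi\omega-\pi\Theta\omega$ is within $O(\rho)$ of
$$\sum_{j=1}^JT^{j-1}\big(c_{\omega_j}-c_{(\Theta\omega)_j}\big).$$
This sum takes at most $|\Lambda|^{2J'}$ values, which proves the claim.

Suppose next that $X$ is a Barański sponge, and let $\lambda_0$ be its smallest coordinate contraction ratio. Let $z_i$ be the shortest prefix of the $i$th coordinate sequence of $\Theta\omega$ with contraction ratio at most $\rho$. Its length is at most $J$. For each $i$, the intervals coded by such prefixes have disjoint interiors and lengths in $[\lambda_0\rho,\rho]$. So the condition $\pi\Theta\omega\in Q$ leaves $O(1)$ possibilities for $(z_1,\dots,z_d)$.

There are at most $|\Lambda|^{J'}$ possibilities for the original letters in the overwritten positions up to $J$. Together with $z_i$, they determine the first $|z_i|$ letters of the $i$th coordinate sequence of $\omega$. This places $\pi\omega$ in a box with sides at most $\rho\lambda_0^{-J'}$, and the claim follows.

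Now $C_1^{J'+1}=O(\rho^{-C_2/n})$ with $C_2$ independent of $n$. Applying the claim to each ball in a cover of $Y$ gives $\dim X\le\dim Y+C_2/n$. Let $n\to\infty$. ∎

### Part 2

Let $\mu$ be ergodic. We pass to its natural extension on $\Lambda^{\mathbb Z}$, with shift $\tau$. Write $\pi\omega=\pi(\omega_0\omega_1\cdots)$ and $\omega^-=(\omega_j)_{j<0}$.

By Oseledets' theorem, the cocycle $G_n(\omega)=T_{\omega_0\cdots\omega_{n-1}}^{-1}$ has exponents $0<\chi_1<\dots<\chi_p$ and an invariant splitting $\bigoplus E_i(\omega)$. For $1\le i\le p$ put
$$U_i=\bigoplus_{j\le i}E_j,\qquad V_i=\bigoplus_{j>i}E_j,\qquad P_i(\omega)=\pi\omega+V_i(\omega).$$
The space $V_i(\omega)$ depends only on $\omega^-$. Let $H=H_0$ be the entropy of $\mu$. Let $H_i$ be the conditional entropy of $\omega_0$ given $(\omega^-,P_i(\omega))$.

Feng's Ledrappier–Young formula [13, Theorem 1.3], which needs no separation assumption, is the first equality in
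$$\dim\pi_*\mu=\sum_{i=1}^p\frac{H_{i-1}-H_i}{\chi_i}=\sum_{i=1}^p(H-H_i)\Big(\frac1{\chi_i}-\frac1{\chi_{i+1}}\Big).\tag{8}$$
The second is summation by parts, with $\chi_{p+1}=\infty$.

**Step 1: the words $u^*$.** Choose a point $(\bar U_i,\bar V_i)_i$ in the support of the law of $(U_i,V_i)_i$, with $\bar U_i\oplus\bar V_i=\mathbb R^d$ for all $i$.

For every word $u$ there is $m\ge1$ such that $T_u^{-m}\bar V_i$ is complementary to $\bar U_i$ for all $i$. Indeed, the product of the determinants expressing these conditions is a linear functional of the $m$th power of the invertible operator $\bigotimes_i\bigwedge^{\dim\bar V_i}T_u^{-1}$. It is nonzero for $m=0$. By Cayley–Hamilton, the identity is a linear combination of positive powers, so it is nonzero for some $m\ge1$. Let $u^*$ be $u$ repeated $m$ times.

Choose compact neighbourhoods $\mathcal U_i$ of $\bar U_i$ and $\mathcal V_i$ of $\bar V_i$. Take them so small that every member of
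$$\mathcal V_i'=\bigcup_{u\in\Lambda^{m_0}}T_{u^*}^{-1}\mathcal V_i$$
is complementary to every member of $\mathcal U_i$. Fix compact neighbourhoods $\mathcal V_i^0\subset\operatorname{int}\mathcal V_i$ of $\bar V_i$. The set
$$Z=\{\omega:\ U_i(\omega)\in\mathcal U_i,\ V_i(\omega)\in\mathcal V_i^0\text{ for all }i\}$$
has positive measure.

**Step 2: a large subsystem.** Let $X^+$ be the closed $1$-neighbourhood of $X$, so that $\phi_aX^+\subset X^+$. Fix $\delta>0$. We claim that for arbitrarily large $n$ there is $\mathcal W\subset\Lambda^n$ with $|\mathcal W|\ge e^{n(H-\delta)}$ such that, for all $i$ and all $V\in\mathcal V_i'$:

- **(W1)** For $w\in\mathcal W$, we have $T_w^{-1}V\in\mathcal V_i$, and the induced map $\mathbb R^d/V\to\mathbb R^d/T_w^{-1}V$ has norm at most $e^{n(\chi_i+\delta)}$.
- **(W2)** Each translate of $V$ meets $\phi_wX^+$ for at most $e^{n(H_i+\delta)}$ words $w\in\mathcal W$.

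For $\omega\in Z$, the members of $\mathcal V_i'$ are graphs of a bounded family of linear maps $V_i(\omega)\to U_i(\omega)$. Hence, for almost every $\omega\in Z$ and uniformly in $V\in\mathcal V_i'$,
$$\operatorname{dist}\big(G_n(\omega)V,\ V_i(\tau^n\omega)\big)\to0.\tag{9}$$
Also, the map induced by $G_n(\omega)$ on $\mathbb R^d/V$ has norm $O(\|G_n(\omega)|_{U_i(\omega)}\|)\le e^{n(\chi_i+o(1))}$. So $\omega_0\cdots\omega_{n-1}$ satisfies (W1) whenever $n$ is large and $\tau^n\omega\in Z$.

For (W2), let $\mathcal P_i$ be the compact space of affine subspaces of dimension $\dim V_i$ that meet $X^+$. There are strictly positive probability vectors $g_i(\cdot\mid\zeta,P)$ on $\Lambda$, continuous in the past $\zeta$ and in $P\in\mathcal P_i$, such that
$$I_i:=-\int\log g_i(\omega_0\mid\omega^-,P_i(\omega))\,d\mu<H_i+\delta.$$
To obtain them, mix the true conditional law with a small multiple of the uniform law, and approximate in $L^1$ by continuous probability vectors with the same positive lower bound.

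Fix any past $\zeta$. If $w=a_0\cdots a_{n-1}$ and $P\in\mathcal P_i$ meets $\phi_wX^+$, put
$$q_P(w)=\prod_{j=0}^{n-1}g_i\big(a_j\ \big|\ \zeta a_0\cdots a_{j-1},\ \phi_{a_0\cdots a_{j-1}}^{-1}P\big).$$
For fixed $P$, the sum of $q_P(w)$ over these words is at most $1$.

Now take $w=\omega_0\cdots\omega_{n-1}$ for a typical $\omega\in Z$. Let $P$ be a translate of some $V\in\mathcal V_i'$ that meets $\phi_wX^+$. The subspace in the $j$th factor has direction $G_j(\omega)V$ and passes within $O(\lambda^{n-j})$ of $\pi\tau^j\omega$. By (9), it is close to $P_i(\tau^j\omega)$ when $j$ and $n-j$ are large. The past in that factor is then close to $(\tau^j\omega)^-$.

Uniform continuity of $\log g_i$ and Birkhoff's theorem give $-\frac1n\log q_P(w)\to I_i$, uniformly over these $P$. Thus, for large $n$,
$$q_P(\omega_0\cdots\omega_{n-1})\ge e^{-n(H_i+\delta)}.\tag{10}$$
The Shannon–McMillan–Breiman theorem also gives $\mu[\omega_0\cdots\omega_{n-1}]\le e^{-n(H-\delta/2)}$ for large $n$.

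Let $Z_n$ be the set of $\omega\in Z\cap\tau^{-n}Z$ for which $n$ is large enough for all these estimates. By ergodicity, $\mu(Z_n)\ge\mu(Z)^2/2$ for infinitely many $n$. For a large such $n$, let $\mathcal W=\{\omega_0\cdots\omega_{n-1}:\omega\in Z_n\}$. The cylinder estimate gives $|\mathcal W|\ge e^{n(H-\delta)}$. Property (W1) was checked above, and (W2) follows by summing (10) over words.

**Step 3: dimension.** Take $n$ so large that also $\|T_{u^*}^{-1}\|\le e^{n\delta}$ for all $u$. Choose $w_1,w_2,\ldots$ independently and uniformly from $\mathcal W$. Let $\nu$ be the law of the point given by Lemma 6. Its support lies in $X\cap S$.

Let $Q=B(x,e^{-nL})$ with $L$ large. Condition on $w_1,\dots,w_{j-1}$, and put $z=u_1^*w_1\cdots w_{j-1}u_j^*$. By (W1) and induction, $V=T_z^{-1}\bar V_i$ lies in $\mathcal V_i'$, and the induced map $\mathbb R^d/\bar V_i\to\mathbb R^d/V$ has norm at most $e^{jn(\chi_i+2\delta)}$. So $\phi_z^{-1}Q$ lies within distance $e^{jn(\chi_i+2\delta)-nL}$ of $P=\phi_z^{-1}x+V$.

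For some $\kappa>0$, each $\phi_wX^+$ with $w\in\mathcal W$ contains the $\kappa$-neighbourhood of $\phi_wX$. Hence there is $C_3$, independent of $Q$, with the following property. If
$$j\le L/(\chi_i+2\delta)-C_3$$
and $\phi_{zw}X$ meets $Q$, then $\phi_wX^+$ meets $P$. By (W2), the conditional probability that $\phi_{zw_j}X$ meets $Q$ is then at most $e^{-n(H-H_i-2\delta)}$.

For each $j$ use the largest admissible $i$, and multiply these bounds. We get $\nu(Q)=O(e^{-nL\,d(\delta)})$, where
$$d(\delta)=\sum_{i=1}^p(H-H_i-2\delta)\Big(\frac1{\chi_i+2\delta}-\frac1{\chi_{i+1}+2\delta}\Big).$$
The mass distribution principle [12] gives $\dim(X\cap S)\ge d(\delta)$. Let $\delta\to0$, use (8), and take the supremum over $\mu$. ∎

## 5. Proof of Theorem B

In the hyperplane absolute game [6], Bob chooses $\gamma\in(0,1/3)$ and a closed ball. When his ball has radius $\rho$, Alice deletes a neighbourhood, of radius at most $\gamma\rho$, of a hyperplane. Bob then chooses a closed ball of radius at least $\gamma\rho$ in what remains. A set is *hyperplane absolute winning* if Alice can always make the intersection of the balls meet it.

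Alice will always use radius $\gamma\rho$. She *waits* by choosing a hyperplane through the centre, which at least halves the radius of Bob's ball.

**Lemma 7.** *There is $c=c(m,\ell,\gamma)>0$ with the following property. Given a ball $Q\subset\mathbb R^m$ of radius $\rho$ and a polynomial $P$ of degree at most $\ell$, Alice can force, in finitely many moves, a ball of radius at least $c\rho$ on which $|P|\ge c\|P\|_Q$.*

*Proof.* We may assume that $Q$ is the unit ball and $\|P\|_Q=1$. We use induction on $\ell$. If $|\nabla P|\le1/4$ on $Q$, then $|P|\ge1/2$ on $Q$. This includes the case $\ell=0$.

Otherwise, apply the inductive hypothesis to a partial derivative. Alice reaches a ball of radius at least $c'$ on which $|\nabla P|\ge c'$, where $c'=c'(m,\ell,\gamma)>0$. For a small constant $\delta<c'$, she waits until the radius $\rho'$ lies in $[\gamma\delta,\delta]$. She then deletes a neighbourhood of the zero set of the linearization of $P$ at the centre. On the next ball,
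$$|P|\ge c'\gamma\rho'-O_{m,\ell}(\rho'^2)\ge c'\gamma^2\delta/2,$$
provided $\delta$ is small enough. ∎

Fix $z\in U_0$, with its order $\ell$. By Lemma 7 followed by one waiting move, and by equivalence of norms on polynomials, there is $c_1\in(0,1)$ with the following property. Given $Q$ and $P$ as in the lemma, Alice can force a ball $Q'$, of at most half the radius of $Q$, such that
$$\min_{Q'}|P|\ge c_1\|P\|_Q,\qquad \|\tilde P\|_{Q'}\ge c_1\|\tilde P\|_Q\ \text{ for all $\tilde P$ of degree at most }\ell.\tag{11}$$

Let $f$ be affine and let $Q$ be a ball of small radius $\rho$ near $z$. Let $P_f$ be the Taylor polynomial of $f\circ F$ of degree $\ell$ at the centre of $Q$. Nondegeneracy gives $\|P_f\|_Q\ge c_2|\nabla f|\rho^\ell$, with $c_2>0$ independent of $f$ and $Q$. Uniform continuity of the $\ell$th derivatives gives $\|f\circ F-P_f\|_Q\le o(\rho^\ell)|\nabla f|$, uniformly. So $z$ has a neighbourhood $O_z\subset U$ such that
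$$\|f\circ F-P_f\|_Q\le\tfrac12c_1\|P_f\|_Q\tag{12}$$
for all balls $Q\subset O_z$ and all affine $f$. In particular, $F(Q)$ lies in no hyperplane.

Alice waits until Bob's ball lies in some $O_z$. If this never happens, the limit point is outside $U_0$, and she wins. Otherwise, call that ball $Q_0$. She now simulates the affine game with $K_n=F(Q_n)$ and $\beta=c_1/3$. When her affine strategy names $f_n$, she forces a ball $Q_{n+1}$ satisfying (11) for $Q=Q_n$ and $P=P_{f_n}$. Inequalities (11) and (12) give (G1) and (G2). The balls shrink to a point whose image under $F$ therefore lies in $S$. ∎

## 6. Proof of Theorem C

Put $X=\operatorname{supp}\mu$. Following [16], a locally finite measure $\mu$ is *friendly* if hyperplanes have measure zero and almost every point has a neighbourhood $U$ with the following property. The measure is doubling on balls in $U$ centred on $X$. Moreover, there are $C',\alpha>0$ such that every such open ball $Q$ satisfies
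$$\mu\{y\in Q:\ |f(y)|<\eta\|f\|_{Q\cap X}\}\le C'\eta^\alpha\mu(Q)$$
for all affine $f$ and all $\eta>0$.

Here (G2) may be impossible to achieve with a ball of comparable radius. We therefore use Proposition 3 directly.

**Cubes.** By [14, Theorem 2.1], $X$ has nested Borel partitions into "cubes" with the following property. For some $c>0$, each cube $D$ of generation $n$ satisfies
$$X\cap B(x_D,c4^{-n})\subset D\subset B(x_D,c^{-1}4^{-n})$$
for some $x_D\in X$. Choose a point of $O\cap X$ with a neighbourhood $U\subset O$ as above, and a sufficiently small cube $D_0$ containing it.

By doubling, each descendant $D$ of $D_0$ has measure comparable to that of its outer ball and to that of each of its children. Hence
$$\mu\{y\in D:\ |f(y)|<\eta\|f\|_D\}\le C_4\eta^\alpha\mu(D).\tag{13}$$
For small $\beta$, therefore, no child of $D$ can lie in $\{|f|<\beta\|f\|_D\}$. So along every chain $D_0\supset D_1\supset\cdots$ of successive children, the sets $K_n=\overline{D_n}$ satisfy (G1). Also, $K_0\subset O\cap X$ lies in no hyperplane. We use the notation of Sections 2 and 3.

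Let $\Omega$ be the compact space of chains. Give it the probability $\mathbb P$ under which a child $D'$ of $D$ is chosen with probability $\mu(D')/\mu(D)$. Let $n(s)$ be the first $n$ with $s_n\ge s$; this is a bounded stopping time. Let $\mathcal G_s$ be the finite $\sigma$-algebra generated by the chain up to time $n(s)$.

**Lemma 8.** *Let $\gamma>0$. Suppose countably many events $\mathcal E_i\in\mathcal G_{t(i)}$ satisfy $\mathbb P(\mathcal E_i\mid\mathcal G_{s(i)})\le p_i$, where $0\le s(i)<t(i)$. Suppose that for every $t$,*
$$\sum_{i:\ t(i)=t}p_i\,e^{\gamma(t-s(i))}\le1-e^{-\gamma}.\tag{14}$$
*Then some chain avoids all the $\mathcal E_i$.*

*Proof.* Let $Z_t\in\mathcal G_t$ be the set of chains avoiding all $\mathcal E_i$ with $t(i)\le t$. We show by induction that $\mathbb P(Z_t)\ge e^{-\gamma}\mathbb P(Z_{t-1})$. The earlier cases give
$$\mathbb P(Z_{t-1}\setminus Z_t)\le\sum_{t(i)=t}p_i\,\mathbb P(Z_{s(i)})\le\mathbb P(Z_{t-1})\sum_{t(i)=t}p_i\,e^{\gamma(t-s(i))},$$
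and (14) completes the step. Thus the $Z_t$ are nested nonempty compact sets. ∎

**The events to avoid.** Fix $0\le s<t$ and $1\le k\le d$. Let $l$ be the first index, if there is one, such that $s_l=s$ and some pair $(t,\Gamma)$ of rank $k$ is exposed at $l$. Select one such $\Gamma$, using a fixed enumeration of subgroups. Let $\mathcal E(s,t,k)$ be the event that $l$ exists and
$$h_{n(t)}(t,\Gamma)<h_l(t,\Gamma)-M(t-s)/2.$$
Since $n(s)\le l<n(t)$, this event belongs to $\mathcal G_t$. Condition on the chain up to $l$, and apply (13) to a witness for $(K_l,t,\Gamma)$. This gives
$$\mathbb P(\mathcal E(s,t,k)\mid\mathcal G_s)\le C_4\,e^{-\alpha A/8}e^{-\alpha\varepsilon(t-s)/8}.\tag{15}$$

Suppose that a chain avoids all these events. We show by induction that each $K_n$ is safe. Let $(t,\Gamma)$, of rank $k$, be first exposed at $l<n$, with $\sigma=t-s_l\ge1$. The subgroup selected in the definition of $\mathcal E(s_l,t,k)$ is selected at or before $l$. It is still exposed at $l$, because the clock has not changed and $h_n$ is nonincreasing in $n$.

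Since $K_l$ is safe, Proposition 3 shows that this subgroup is $\Gamma$. It was therefore selected exactly at $l$. By Lemma 1(c),
$$h_n(t,\Gamma)\ge h_{n(t)}(t,\Gamma)-C\ge h_l(t,\Gamma)-M(\sigma)/2-C.$$
This gives (5), so $K_n$ is safe. By Lemma 5, the limit point of the chain lies in $Y:=\mathrm{Bad}(r)\cap K_0$.

Fix $0<\gamma<\alpha\varepsilon/8$. By (15), for large $A$ these events contribute at most $(1-e^{-\gamma})/2$ to each sum (14). Lemma 8 shows that $Y\ne\emptyset$.

**Dimension.** Suppose that $\dim Y<\delta-\gamma$ for some $\delta<\inf_{O\cap X}\underline d_\mu$. The set $Y$ is the union of the sets
$$Y_j=\{y\in Y:\ \mu(B(y,2\rho))\le\rho^\delta\text{ for all }\rho\le1/j\}.$$
Covering each $Y_j$ separately, we cover $Y$ by countably many balls $B(y_i,\rho_i)$ with $\rho_i\le1$ and $\mu(B(y_i,2\rho_i))\le\rho_i^\delta$, and with $\sum\rho_i^{\delta-\gamma}$ as small as we please.

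Let $t(i)\ge1$ be least with $\sqrt dRe^{-t(i)}<\rho_i$. The event that $K_{n(t(i))}$ meets $B(y_i,\rho_i)$ belongs to $\mathcal G_{t(i)}$ and has probability at most $\rho_i^\delta/\mu(D_0)$. Add these events to our list, with $s(i)=0$. Their total contribution to (14) is $O(\sum\rho_i^{\delta-\gamma})$, so Lemma 8 still applies. It produces a point of $Y$ outside the cover, a contradiction.

Hence $\dim Y\ge\inf_{O\cap X}\underline d_\mu-\gamma$. Let $\gamma\to0$. ∎
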